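\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title[Quasiconformal maps on combinatorially Loewner spaces]{Quasiconformality and quasisymmetry on combinatorially Loewner spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30L10, 30C65, 20F67, 28A80}
\keywords{Quasiconformal mappings, quasisymmetric mappings, combinatorial Loewner property, discrete modulus, Menger sponge, Laakso spaces, hyperbolic groups}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oB}{\overline{B}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
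\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\begin{abstract}
Heinonen and Koskela proved that quasiconformal homeomorphisms between Loewner spaces are quasisymmetric. We prove this for all compact spaces with the combinatorial Loewner property, whether or not they attain their conformal dimension. The result covers the Menger sponge, the Sierpi\'nski carpet, the Laakso-type counterexamples to Kleiner's conjecture and the boundaries of many hyperbolic groups. In place of a Loewner metric, we use a possibly degenerate limit of optimal densities at the critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

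\subsection{Overview}

A homeomorphism between metric spaces is \emph{quasiconformal} if it distorts infinitesimal balls by a bounded amount, and \emph{quasisymmetric} if it distorts the relative distances of all triples of points in a controlled way; see Subsection \ref{sub:qc} for the definitions. Quasisymmetric maps are always quasiconformal. The \emph{local-to-global problem} asks for which spaces the converse holds. It fails on the line and holds in $\R^n$ for $n\geq 2$, by work of Gehring \cite{Ge}. Heinonen and Koskela proved it for Carnot groups \cite{HK95} and then for Ahlfors regular \emph{Loewner spaces} \cite{HK98}. The problem is of particular interest for boundaries of hyperbolic groups, where the quasisymmetric maps are exactly the maps induced by quasi-isometries.

Few self-similar sets and group boundaries are known to carry a Loewner metric. Many more have the \emph{combinatorial Loewner property} (CLP) of Bourdon and Kleiner \cite{Kl,BouK}. Examples are the Sierpi\'nski carpet, the Menger sponge, the boundaries of various Coxeter groups \cite{BouK}, and the boundaries of some hyperbolic buildings of dimensions three and four \cite{Cl}. Kleiner \cite[Conjecture 7.5]{Kl} conjectured that self-similar CLP spaces are quasisymmetric to Loewner spaces, which would have made the theory of Heinonen and Koskela available on all of them. Anttila and Eriksson-Bique \cite{AE} disproved this conjecture. Anttila, Eriksson-Bique and Rainio \cite{AER} then determined exactly when it fails among symmetric Laakso-type fractal spaces. This leaves the question of whether the local-to-global theorem itself holds on CLP spaces.

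In this paper, we answer the question affirmatively. No self-similarity, Ahlfors regularity or attainment of the conformal dimension is assumed.

\subsection{Main Theorem}

A $Q$-CLP space is a compact doubling space in which the discrete $Q$-modulus of curves obeys the Loewner estimates; see Definition \ref{def:CLP}. We refer to the constants and functions in that definition as the \emph{data} of the space.

\begin{theorem}\label{thm:main}
Let $X$ be a $p$-CLP space and $Y$ a $Q$-CLP space.
\begin{enumerate}[\upshape(1)]
\item A homeomorphism $f\colon X\to Y$ is quasiconformal if and only if it is quasisymmetric.
\item If $f\colon\Omega\to\Omega'$ is an $H$-quasiconformal homeomorphism between non-empty open sets $\Omega\subset X$ and $\Omega'\subset Y$, then $p=Q$. Moreover, every point of $\Omega$ has a neighborhood on which $f$ is $\eta$-quasisymmetric, where $\eta$ depends only on $H$ and the data.
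\end{enumerate}
\end{theorem}

Part (1) is also quantitative, once the map is normalized at three points. It follows that the quasiconformal self-homeomorphisms of a CLP space form a group. For the standard examples, we obtain the following.

\begin{corollary}\label{cor:examples}
Every quasiconformal self-homeomorphism of the Menger sponge, or of a symmetric Laakso-type fractal space of conformal dimension greater than one, is quasisymmetric. Every quasiconformal self-homeomorphism of the standard Sierpi\'nski carpet is a Euclidean isometry.
\end{corollary}

The first assertion includes Laakso-type spaces that are not quasisymmetric to any Loewner space. For group boundaries, it is enough that one of the two spaces is CLP.

\begin{theorem}\label{thm:groups}
Let $G$ and $G'$ be hyperbolic groups, and equip their boundaries with visual metrics. If $\partial G$ or $\partial G'$ is CLP, then every quasiconformal homeomorphism $\partial G\to\partial G'$ is quasisymmetric, and hence is induced by a quasi-isometry $G\to G'$.
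\end{theorem}

\subsection{The construction of potentials using optimal densities}

Our construction resembles the construction of metrics in \cite{AER}. There, the optimal density $\rho^*$ of a modulus problem at the critical exponent $Q$ is propagated through the scales as a multiplicative cascade. A cell of weight $\rho$ receives measure $\rho^Q$, and distances are measured along chains of cells whose levels may be mixed. Admissibility guarantees that passing to finer levels does not shorten a chain. If $\rho^*$ is positive, the result is an Ahlfors $Q$-regular metric. If $\rho^*$ vanishes on a \emph{removable edge}, the cascade lives on a porous subset and the conformal dimension is not attained.

We observe that the degenerate cascade is still good enough for the local-to-global problem. The degeneration destroys the positivity of distances and the doubling of the measure. It does not destroy the bound of the $Q$-th power of the diameter of a cell by its measure, and this bound is all that we need. A general CLP space has no generator, and we obtain a similar bound from a weak limit of optimal densities. Below, $\Gamma(E,F)$ is the family of curves that meet $E$ and $F$, and $\Mod_Q(\,\cdot\,,k)$ is the discrete modulus at scale $2^{-k}$.

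\begin{theorem}\label{thm:potential}
Let $Y$ be a $Q$-CLP space. There are $C,\lambda\geq1$, depending only on the data, with the following property. For any disjoint continua $E,F\subset Y$, there are a continuous function $u\colon Y\to[0,1]$, with $u|_E=0$ and $u|_F=1$, and a Borel measure $\mu$ such that
\[
\mu(Y)\leq C\liminf_{k\to\infty}\Mod_Q(\Gamma(E,F),k)<\infty
\]
and
\begin{equation}\label{eq:potential}
\osc(u,B(z,s))^Q\leq\mu\big(B(z,\lambda s)\setminus\{z\}\big)
\end{equation}
for all $z\in Y$ and $0<s<\frac14\min\{\diam E,\diam F\}$.
\end{theorem}

We call $(u,\mu)$ a \emph{potential} for $(E,F)$. Since \eqref{eq:potential} holds at all small scales at once, a potential can be tested on covers of mixed levels. Such covers cannot be avoided, because the scale at which quasiconformality takes effect varies from point to point.

The classical argument now chooses balls whose images contain disjoint balls of comparable size, and uses the doubling of the measure. We cannot do this. Instead, we exhaust the domain by compact sets and use a single scale \emph{in the target} on each of them. The resulting covering lemma, Proposition \ref{prop:cover}, works for every finite measure. It yields the following inequality, in which $\Gamma(E,F;D)$ consists of the curves of $\Gamma(E,F)$ that lie in $D$.

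\begin{theorem}\label{thm:modulus}
Let $X$ and $Y$ be $Q$-CLP spaces, and let $f\colon\Omega\to\Omega'$ be an $H$-quasiconformal homeomorphism between open subsets of $X$ and $Y$. For every compact $D\subset\Omega$ and all disjoint continua $E,F\subset D$,
\[
\limsup_{k\to\infty}\Mod_Q(\Gamma(E,F;D),k)\leq C\liminf_{k\to\infty}\Mod_Q(\Gamma(fE,fF),k),
\]
where $C$ depends only on $H$ and the data.
\end{theorem}

\subsection{Loewner spaces and Sobolev spaces}

The closest earlier result is the theorem of Heinonen and Koskela \cite{HK98}. Balogh, Koskela and Rogovin \cite{BKR} and Williams \cite{Wi} weakened its assumption on the map, but retained volume growth conditions and the use of rectifiable curves. To our knowledge, Theorem \ref{thm:main} was not known for any of the examples above that lacks a known Loewner metric. Our argument also recovers the compact case of the theorem of Heinonen and Koskela; see Remark \ref{rmk:regular}.

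Several ingredients have precedents. The passage from a modulus inequality to quasisymmetry is that of \cite{HK98}. The proof of \eqref{eq:potential} combines Lebesgue's straightening of functions with a discrete form of Gehring's oscillation estimate. Limits of discrete energies underlie the Sobolev spaces and energy measures of Kigami \cite{Ki} and Murugan and Shimizu \cite{MS}; see \cite{Mu} for generalized carpets and \cite{AES} for Laakso-type spaces. Our measures are of the same nature, although we do not use those theories. Moduli defined through covers of mixed levels go back to Pansu \cite{Pa} and Tyson \cite{Ty}. Eriksson-Bique \cite{EB} compared such a modulus with the single-scale modulus on CLP spaces, and Proposition \ref{prop:mixed} is a variant of his comparison.

\subsection{Outline of the paper}

Section \ref{sec:prelim} fixes the terminology and derives the connectivity properties of CLP spaces. In Section \ref{sec:potential}, we construct potentials and prove Theorem \ref{thm:potential}. Section \ref{sec:moduli} contains the covering arguments and the proofs of Theorems \ref{thm:modulus} and \ref{thm:main}. In Section \ref{sec:examples}, we prove Theorem \ref{thm:groups} and Corollary \ref{cor:examples}, and discuss the role of the hypotheses.

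\section{Preliminaries}\label{sec:prelim}

\subsection{Metric geometry}

All metrics are denoted by $d$. We write $B(x,r)$ and $\oB(x,r)$ for open and closed balls, and $tB:=B(x,tr)$ if $B=B(x,r)$. A \emph{continuum} is a compact connected set with more than one point. A \emph{curve} is a continuous map of a compact interval, which we identify with its image. For a real-valued function $w$, we set
\[
\osc(w,A):=\sup_{a,b\in A}|w(a)-w(b)|.
\]
The \emph{relative distance} of two continua is
\[
\Delta(E,F):=\frac{\dist(E,F)}{\min\{\diam E,\diam F\}}.
\]

A space is \emph{doubling} if every ball can be covered by a fixed number of balls of half the radius. In that case, the size of an $r$-separated subset of a ball of radius $tr$ is bounded in terms of $t$ and the doubling constant. A space is \emph{$\Lambda$-linearly connected}, for $\Lambda\geq1$, if any two points $a,b$ lie in a connected subset of $\oB(a,\Lambda d(a,b))$. A compact space with this property is locally connected, so the components of its open subsets are open and path connected.

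We use two classical facts from topology.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $K$ is a continuum, $x\in K$ and $K\not\subset\oB(x,r)$, then $K\cap\oB(x,r)$ contains a continuum of diameter at least $r$. This is the boundary bumping theorem \cite[Chapter V]{Na}.
\item\label{T2} If $U$ is a connected subset of a connected space $Y$, and $W$ is a component of $Y\setminus U$, then $Y\setminus W$ is connected \cite[\S46]{Ku}.
\end{enumerate}

\subsection{Quasiconformal maps}\label{sub:qc}

Let $f\colon\Omega\to\Omega'$ be a homeomorphism between open subsets of compact metric spaces, and let $H\geq1$. Put
\begin{align*}
L_f(x,r)&:=\sup\{d(fx,fz)\mid z\in\Omega,\ d(x,z)\leq r\},\\
l_f(x,r)&:=\inf\{d(fx,fz)\mid z\in\Omega,\ d(x,z)\geq r\}.
\end{align*}
The map $f$ is \emph{$H$-quasiconformal} if
\[
\limsup_{r\to0}\frac{L_f(x,r)}{l_f(x,r)}\leq H\quad\text{for all }x\in\Omega.
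\]
An embedding $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,a)\leq t\,d(x,b)$ implies $d(fx,fa)\leq\eta(t)\,d(fx,fb)$. Such a map is $\eta(1)$-quasiconformal. Inverses and compositions of quasisymmetric maps are quasisymmetric. An embedding is \emph{weakly $H$-quasisymmetric} if $d(x,a)\leq d(x,b)$ implies $d(fx,fa)\leq H\,d(fx,fb)$.

\begin{lemma}[{\cite[Theorem 10.19]{He}}]\label{lem:weak}
A weakly $H$-quasisymmetric embedding of a path connected doubling space into a doubling space is $\eta$-quasisymmetric, where $\eta$ depends only on $H$ and the doubling constants.
\end{lemma}

It is convenient to work with a condition that is weaker than quasiconformality and is visibly stable under quasisymmetric changes of the metrics.

\begin{definition}\label{def:DH}
For $j\in\N$, let $\Omega_j$ be the set of points $x\in\Omega$ such that, for all $z,w\in\Omega$,
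\begin{equation}\label{eq:DH}
H\,d(x,z)<d(x,w)<1/j\quad\Longrightarrow\quad d(fx,fz)\leq H\,d(fx,fw).
\end{equation}
We say that $f$ satisfies $(D_H)$ if $\Omega=\bigcup_j\Omega_j$.
\end{definition}

Each $\Omega_j$ is closed in $\Omega$, because the hypothesis of \eqref{eq:DH} is an open condition on $x$ and the conclusion is a closed one. Taking $r=d(x,w)$ shows that every $H$-quasiconformal map satisfies $(D_{H+1})$. We will prove all our results for maps that satisfy $(D_H)$.

\begin{lemma}\label{lem:compose}
Suppose that $f$ satisfies $(D_H)$ and that $q$ is a quasisymmetric homeomorphism between open sets. Then $q\circ f$ and $f\circ q$ satisfy $(D_{H'})$ for some $H'$, wherever they are defined.
\end{lemma}

\begin{proof}
Let $q$ be $\eta$-quasisymmetric. For $q\circ f$, take $H'=\max\{H,\eta(H)\}$. For $f\circ q$, take $H'\geq H$ with $\eta(1/H')<1/H$. Then $H'd(x,z)<d(x,w)$ implies $H\,d(qx,qz)<d(qx,qw)$, and $d(qx,qw)$ is small when $w$ is close to $x$.
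\end{proof}

\subsection{Modulus and the combinatorial Loewner property}

Let $X$ be a compact metric space and $\kappa\geq1$. A \emph{$\kappa$-approximation} is a sequence $(\cV_k)_{k\in\N}$ of finite open covers of $X$ such that each $v\in\cV_k$ has a center $z_v$ with
\[
B(z_v,\kappa^{-1}2^{-k})\subset v\subset B(z_v,\kappa2^{-k}),
\]
and the inner balls of distinct members of $\cV_k$ are disjoint. A \emph{density} is a function $\rho\colon\cV_k\to[0,\infty)$. The $\rho$-length of a curve $\gamma$ is
\[
L_\rho(\gamma):=\sum_{v\cap\gamma\neq\varnothing}\rho(v).
\]
A density is \emph{admissible} for a family of curves $\Gamma$ if $L_\rho(\gamma)\geq1$ for all $\gamma\in\Gamma$, and
\[
\Mod_Q(\Gamma,k):=\min\Big\{\sum_{v\in\cV_k}\rho(v)^Q\ \Big|\ \rho\text{ is admissible for }\Gamma\Big\}.
\]
A minimizer is called \emph{optimal}. The modulus is monotone and subadditive in $\Gamma$, and it vanishes on the empty family.

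The following definition is due to Bourdon and Kleiner \cite{BouK}. We state the upper bound for concentric balls, as in \cite{Cl,AE}.

\begin{definition}\label{def:CLP}
Let $Q>1$. A compact, doubling, path connected space $X$ with more than one point is \emph{$Q$-CLP} if there are a $\kappa$-approximation and non-increasing positive functions $\phi$ and $\psi$, with $\psi(A)\to0$ as $A\to\infty$, such that the following hold.
\begin{enumerate}[label=(CLP\arabic*), leftmargin=*]
\item\label{CLP1} If $E,F$ are disjoint continua with $\Delta(E,F)\leq t$, and if $2^{-k}\leq\min\{\diam E,\diam F\}$, then $\Mod_Q(\Gamma(E,F),k)\geq\phi(t)$.
\item\label{CLP2} If $x\in X$, $A\geq2$ and $2^{-k}\leq r$, then
\[
\Mod_Q\big(\Gamma(B(x,r),X\setminus B(x,Ar)),k\big)\leq\psi(A).
\]
\end{enumerate}
The \emph{data} of $X$ are $Q$, $\kappa$, $\phi$, $\psi$ and the doubling constant.
\end{definition}

The next two lemmas are standard \cite{BouK}. We include the proofs, since we need these particular forms.

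\begin{lemma}\label{lem:local}
Let $X$ be $Q$-CLP and $t\geq1$. There are $\lambda_t\geq6$ and $c_t\in(0,1]$, depending only on $t$ and the data, with the following property. If $E,F\subset\oB(x,2r)$ are disjoint continua of diameter at least $r/t$, and $2^{-k}\leq r/\lambda_t$, then
\[
\Mod_Q\big(\Gamma(E,F;B(x,\lambda_tr)),k\big)\geq c_t.
\]
If also $E\cap B(x,r)=\varnothing$, then the same bound holds with $B(x,\lambda_tr)\setminus B(x,r/\lambda_t)$ in place of $B(x,\lambda_tr)$.
\end{lemma}

\begin{proof}
Let $c_t=\min\{1,\phi(4t)/3\}$, and choose $\lambda_t\geq\max\{6,t\}$ with $\psi(\lambda_t/3)\leq c_t$. By \ref{CLP1}, the family $\Gamma(E,F)$ has modulus at least $3c_t$. Its curves all meet $B(x,3r)$, so by \ref{CLP2} those that leave $B(x,\lambda_tr)$ have modulus at most $c_t$. If $E\cap B(x,r)=\varnothing$, then those that meet $B(x,r/\lambda_t)$ have modulus at most $\psi(\lambda_t)\leq c_t$. Both claims follow from subadditivity.
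\end{proof}

\begin{lemma}\label{lem:LLC}
Let $X$ be $Q$-CLP. There is $\Lambda\geq1$, depending only on the data, such that:
\begin{enumerate}[\upshape(1)]
\item any $a,b\in X$ are joined by a curve in $\oB(a,\Lambda d(a,b))$;
\item any $a,b\in X\setminus B(x,r)$ are joined by a curve that avoids $B(x,r/\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $r=d(a,b)>0$. Follow a curve from $a$ to $b$ until it first reaches distance $r/3$ from $a$, and call this part $E$. Define $F\ni b$ in the same way. By Lemma \ref{lem:local}, some curve in $B(a,\lambda_3r)$ meets both $E$ and $F$. Together with $E$ and $F$, it joins $a$ to $b$.

For (2), we may assume that $s:=d(x,a)\leq d(x,b)$. Follow a curve from $b$ to $x$ until it first meets $\oB(x,s)$, at a point $b'$. Next, follow curves from $a$ and from $b'$ to $x$ until they first reach distance $s/3$ from their starting points. This gives curves $E\ni a$ and $F\ni b'$, of diameter at least $s/3$, in $\oB(x,4s/3)\setminus B(x,2s/3)$. Either they intersect, or by Lemma \ref{lem:local} they are joined by a curve that avoids $B(x,2s/(3\lambda_3))$. Thus, $\Lambda=2\lambda_3$ works in both parts.
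\end{proof}

\section{Construction of potentials}\label{sec:potential}

Throughout this section, $Y$ is a $Q$-CLP space. The letter $C$ denotes constants that depend only on its data.

\subsection{Densities and functions}

We first explain how to pass between densities and functions. The functions need not be continuous.

Let $\gamma$ be a curve. The non-empty sets $v\cap\gamma$, for $v\in\cV_k$, form an open cover of a connected space. Hence, if $v$ and $v'$ meet $\gamma$, there are \emph{distinct} sets $v=v_1,\dots,v_m=v'$ in $\cV_k$ such that
\begin{equation}\label{eq:chain}
v_l\cap v_{l+1}\cap\gamma\neq\varnothing\quad\text{for }1\leq l<m.
\end{equation}
In particular, for every bounded function $w$ and all $a\in v$ and $a'\in v'$,
\begin{equation}\label{eq:oscsum}
|w(a)-w(a')|\leq\sum_{v''\cap\gamma\neq\varnothing}\osc(w,v'').
\end{equation}

Conversely, we say that a density $\rho$ on $\cV_k$ \emph{controls} a function $w$ if $\osc(w,\gamma)\leq L_\rho(\gamma)$ for every curve $\gamma$. To such a density we attach the measure
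\[
\mu_\rho:=\sum_{v\in\cV_k}\rho(v)^Q\delta_{z_v}.
\]

\begin{lemma}\label{lem:control}
If $\rho\colon\cV_k\to[0,\infty)$ controls $w$, then for every non-empty $S\subset Y$,
\[
\sum_{v\cap S\neq\varnothing}\osc(w,v)^Q\leq C\mu_\rho\big(\{y\mid\dist(y,S)\leq C2^{-k}\}\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:LLC}, each point of $v$ is joined to $z_v$ by a curve in $\oB(z_v,\Lambda\kappa2^{-k})$. Write $v'\sim v$ if $d(z_v,z_{v'})\leq(\Lambda+1)\kappa2^{-k}$. Then $\osc(w,v)\leq2\sum_{v'\sim v}\rho(v')$. The relation $\sim$ is symmetric, and by the doubling property each $v$ is related to at most $C$ sets. The claim follows from H\"older's inequality by summing over $v$.
\end{proof}

Given a non-empty set $E\subset Y$ and a density $\rho$, define the \emph{distance function} $w_{E,\rho}$ to be zero on $E$, and set
\[
w_{E,\rho}(x):=\min\big\{1,\ \inf\{L_\rho(\sigma)\mid\sigma\in\Gamma(E,\{x\})\}\big\}\quad\text{for }x\notin E.
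\]

\begin{lemma}\label{lem:distance}
The function $w=w_{E,\rho}$ has the following properties.
\begin{enumerate}[\upshape(1)]
\item The density $\rho$ controls $w$.
\item If $F\cap E=\varnothing$ and $\rho$ is admissible for $\Gamma(E,F)$, then $w|_F=1$.
\item If $E$ is connected, then $\{w<t\}$ is connected for every $t\in(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,x'$ lie on a curve $\gamma$. If $x\in E$, then $w(x')\leq L_\rho(\gamma)$. Otherwise, for each $\sigma\in\Gamma(E,\{x\})$, the set $\sigma\cup\gamma$ is a curve in $\Gamma(E,\{x'\})$ of $\rho$-length at most $L_\rho(\sigma)+L_\rho(\gamma)$. In both cases $w(x')\leq w(x)+L_\rho(\gamma)$, which proves (1). Part (2) is immediate. For (3), a point of $\{w<t\}\setminus E$ lies on a curve $\sigma$ that meets $E$ and has $L_\rho(\sigma)<t$. This curve is contained in $\{w<t\}$.
\end{proof}

\subsection{Straightening}

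The superlevel sets of a distance function may be disconnected. We correct this by lowering the function on all but one of their components.

\begin{lemma}\label{lem:straight}
Let $E,F\subset Y$ be disjoint continua, and let $\rho$ be admissible for $\Gamma(E,F)$. There is a function $u\colon Y\to[0,1]$, controlled by $\rho$, with $u|_E=0$ and $u|_F=1$, such that for every $t\in(0,1)$:
\begin{enumerate}[\upshape(1)]
\item there is a connected set $A_t\supset E$ with $\{u<t\}\subset A_t\subset\{u\leq t\}$;
\item there is a connected set $W_t\supset F$ with $\{u>t\}\subset W_t\subset\{u\geq t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=w_{E,\rho}$. For $t\in(0,1]$, let $W_t$ be the component of $\{w\geq t\}$ that contains $F$. These sets decrease as $t$ increases. Define
\[
u(x):=\sup\big(\{0\}\cup\{t\mid x\in W_t\}\big).
\]
Then $u|_E=0$, $u|_F=1$, and (2) holds. The set $A_t:=Y\setminus W_t$ is connected by Lemma \ref{lem:distance}(3) and \ref{T2}, which gives (1).

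To see that $\rho$ controls $u$, let $x,x'$ lie on a curve $\gamma$, and put $L=L_\rho(\gamma)$. If $x\in W_t$ with $t>L$, then $w\geq t-L$ on $\gamma$. So $W_t\cup\gamma$ is a connected subset of $\{w\geq t-L\}$ that contains $F$, and therefore $x'\in W_{t-L}$. Hence, $u(x')\geq u(x)-L$.
\end{proof}

For a straightened function, any oscillation on a ball persists across a surrounding annulus. The lower bound \ref{CLP1} turns this into an estimate.

\begin{lemma}\label{lem:osc}
Let $\rho\colon\cV_k\to[0,\infty)$ and $u$ be as in Lemma \ref{lem:straight}. Let $z\in Y$ and $0<s<\frac14\min\{\diam E,\diam F\}$. If $k$ is sufficiently large in terms of $s$ and the data, then
\[
\osc(u,B(z,s))^Q\leq C\mu_\rho\big(\{y\mid s/(2\lambda_2)\leq d(z,y)\leq2\lambda_2s\}\big).
\]
\end{lemma}

\begin{proof}
Suppose that $a,b\in B(z,s)$ and $u(a)<t<t'<u(b)$. The closures of $A_t$ and $W_{t'}$ are continua that meet $B(z,s)$ and have diameter greater than $4s$. Each of them therefore contains a point at distance $3s/2$ from $z$. Applying \ref{T1} at these points, we find continua
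\[
K\subset\overline{A_t}\quad\text{and}\quad K'\subset\overline{W_{t'}}
\]
of diameter at least $s/2$ in $\oB(z,2s)\setminus B(z,s)$. Since the members of $\cV_k$ are open, those that meet $K$ contain a point where $u\leq t$, and those that meet $K'$ contain a point where $u\geq t'$.

Let $R=B(z,\lambda_2s)\setminus B(z,s/\lambda_2)$ and assume that $2^{-k}\leq s/\lambda_2$. We claim that
\begin{equation}\label{eq:annulus}
c_2(t'-t)^Q\leq\sum_{v\cap R\neq\varnothing}\osc(u,v)^Q.
\end{equation}
If $K\cap K'\neq\varnothing$, then a single set $v$ containing a common point has $\osc(u,v)\geq t'-t$. Otherwise, consider the density that equals $\osc(u,v)/(t'-t)$ when $v$ meets $R$ and vanishes elsewhere. By \eqref{eq:oscsum}, it is admissible for $\Gamma(K,K';R)$, and so \eqref{eq:annulus} follows from Lemma \ref{lem:local}.

Now take the supremum over $a,b,t,t'$ in \eqref{eq:annulus}, and apply Lemma \ref{lem:control} with $S=R$. For large $k$, the $C2^{-k}$-neighborhood of $R$ lies in the annulus of the statement.
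\end{proof}

\subsection{Limit measure}

We can now let the scale tend to zero.

\begin{proof}[Proof of Theorem \ref{thm:potential}]
Let $M=\liminf_k\Mod_Q(\Gamma(E,F),k)$. Covering $E$ with finitely many balls of radius $\dist(E,F)/2$ centered in $E$, and using \ref{CLP2}, we see that $M<\infty$.

Let $\rho_k$ be optimal for $\Gamma(E,F)$ at level $k$, and let $u_k$ be given by Lemma \ref{lem:straight}. Pass to a subsequence along which $\mu_{\rho_k}(Y)\to M$ and $\mu_{\rho_k}$ converges weakly to a measure $\mu_\infty$. Then $\mu_\infty(Y)=M$. Let $u$ be a cluster point of the corresponding sequence $(u_k)$ in the compact product space $[0,1]^Y$. We have $u|_E=0$, $u|_F=1$ and
\[
|u(a)-u(b)|\leq\limsup_{k\to\infty}|u_k(a)-u_k(b)|\quad\text{for all }a,b\in Y.
\]
The annulus $R^*$ in Lemma \ref{lem:osc} is compact, so $\limsup_k\mu_{\rho_k}(R^*)\leq\mu_\infty(R^*)$. Therefore,
\[
\osc(u,B(z,s))^Q\leq C\mu_\infty(R^*)\leq C\mu_\infty\big(B(z,3\lambda_2s)\setminus\{z\}\big).
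\]
This is \eqref{eq:potential} with $\mu=C\mu_\infty$ and $\lambda=3\lambda_2$. As $\mu$ is finite, the right-hand side tends to zero with $s$. Thus, $u$ is continuous.
\end{proof}

\section{Moduli and quasiconformal maps}\label{sec:moduli}

In this section, we pull back a potential from the target and use it to build admissible densities in the domain.

\subsection{Covers of mixed levels}

The first step converts a cover by balls of arbitrary sizes into a density at a single fine level. The balls may overlap arbitrarily.

\begin{proposition}\label{prop:mixed}
Let $X$ be $p$-CLP, let $E,F\subset D\subset X$, and let $B_1,\dots,B_n$ be balls that cover $D$. Suppose that $w$ is a function on $\bigcup_i3B_i$ with $w|_E=0$ and $w|_F=1$, and that $\omega_i:=\osc(w,3B_i)\leq1/2$ for all $i$. Then
\[
\limsup_{k\to\infty}\Mod_p(\Gamma(E,F;D),k)\leq C\sum_{i=1}^n\omega_i^p,
\]
where $C$ depends only on the data of $X$.
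\end{proposition}

\begin{proof}
Let $k$ be so large that $2\kappa2^{-k}$ is at most the smallest of the radii. Let $\rho_i$ be optimal for $\Gamma(B_i,X\setminus2B_i)$ at level $k$, and put $\chi_i=w_{B_i,\rho_i}$. By \ref{CLP2} and Lemmas \ref{lem:control} and \ref{lem:distance},
\[
\chi_i=0\text{ on }B_i,\qquad\chi_i=1\text{ on }X\setminus2B_i,\qquad\sum_{v\in\cV_k}\osc(\chi_i,v)^p\leq C.
\]
Define
\[
\rho(v):=2\max_{1\leq i\leq n}\omega_i\osc(\chi_i,v).
\]
Bounding the maximum of the $p$-th powers by their sum, we get $\sum_v\rho(v)^p\leq C\sum_i\omega_i^p$. It remains to check that $\rho$ is admissible.

Let $\gamma\in\Gamma(E,F;D)$. By \eqref{eq:chain}, there are distinct sets $v_1,\dots,v_m\in\cV_k$ and points $x_0,\dots,x_m\in\gamma$ such that $x_0\in E$, $x_m\in F$ and $x_{l-1},x_l\in v_l$. Starting from $j=0$, we repeat the following step. Choose $i$ with $x_j\in B_i$.

If some later point of the sequence lies outside $2B_i$, let $x_{j'}$ be the first such point. By the choice of $k$, we have $x_{j'}\in3B_i$. Hence,
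\[
|w(x_{j'})-w(x_j)|\leq\omega_i=\omega_i\big(\chi_i(x_{j'})-\chi_i(x_j)\big)\leq\frac12\sum_{l=j+1}^{j'}\rho(v_l),
\]
and we continue from $j'$. If there is no such point, then $|w(x_m)-w(x_j)|\leq\omega_i\leq1/2$, and we stop.

The sets $v_l$ are distinct and meet $\gamma$. Adding the estimates therefore gives $1\leq\frac12L_\rho(\gamma)+\frac12$.
\end{proof}

\subsection{Covers adapted to a map}

The next proposition is the only step in the proof of the modulus inequality that uses quasiconformality. No regularity is required of the measure.

\begin{proposition}\label{prop:cover}
Let $X$ and $Y$ be compact doubling spaces, and let $f\colon\Omega\to\Omega'$ be a homeomorphism between open subsets that satisfies $(D_H)$. Let $D\subset\Omega$ be compact, let $\mu$ be a finite Borel measure on $Y$, and let $\lambda\geq1$ and $\varepsilon>0$. Then there are balls $B_1,\dots,B_n$ covering $D$, and balls $B_1',\dots,B_n'$ in $Y$ of radius less than $\varepsilon$, such that $3B_i\subset\Omega$, $f(3B_i)\subset B_i'$ and
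\[
\sum_{i=1}^n\mu(\lambda B_i')\leq C(\mu(Y)+\varepsilon).
\]
Here, $C$ depends only on $H$, $\lambda$ and the doubling constants.
\end{proposition}

\begin{proof}
Let $\Omega_j$ be as in Definition \ref{def:DH}. We choose finitely many open balls at each stage $j=1,2,\dots$. Let $O_{j-1}$ be the union of the balls chosen before stage $j$, and put
\[
K_j:=(D\cap\Omega_j)\setminus O_{j-1}.
\]
This set is compact, and the balls of stage $j$ will cover it. Consequently, the sets $K_j$ are pairwise disjoint. If $K_j$ is empty, we choose no balls.

Otherwise, fix $s>0$ so small that $4Hs<\varepsilon$ and the following hold.
\begin{enumerate}[(a)]
\item The $4\lambda Hs$-neighborhood of $f(K_j)$ has measure at most $\mu(f(K_j))+2^{-j}\varepsilon$.
\item If $T\subset K_j$ and $\diam f(T)\leq2s$, then $\diam T<\min\{1/j,\dist(D,X\setminus\Omega)\}$.
\end{enumerate}
This is possible because $f(K_j)$ is compact and $f^{-1}$ is uniformly continuous on it. The distance to the empty set is taken to be infinite. Let $\{y_\alpha\}$ be a maximal $s$-separated subset of $f(K_j)$. The non-empty compact sets
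\[
T_\alpha:=K_j\cap f^{-1}(\oB(y_\alpha,s))
\]
cover $K_j$. We claim that each $T_\alpha$ can be covered by at most $N$ balls $B$ satisfying
\begin{equation}\label{eq:image}
3B\subset\Omega\quad\text{and}\quad f(3B)\subset B(y_\alpha,4Hs),
\end{equation}
where $N$ depends only on $H$ and the doubling constant of $X$.

If $T_\alpha$ is a single point, then one small ball will do, by continuity. Suppose that $\tau:=\diam T_\alpha>0$. By the doubling property, $T_\alpha$ is covered by at most $N$ balls $B=B(x,\tau/(6H))$ with $x\in T_\alpha$. For each such $x$, there is $w\in T_\alpha$ with $d(x,w)\geq\tau/2$. If $z\in3B$, then (b) gives $z\in\Omega$ and
\[
H\,d(x,z)<\tau/2\leq d(x,w)<1/j.
\]
Since $x\in\Omega_j$, it follows that $d(fx,fz)\leq H\,d(fx,fw)\leq2Hs$. Thus, $d(y_\alpha,fz)\leq(2H+1)s<4Hs$, which proves the claim.

These are the balls of stage $j$. To each ball $B$ chosen for $T_\alpha$, we assign $B'=B(y_\alpha,4Hs)$. The points $y_\alpha$ are $s$-separated, so the balls $B(y_\alpha,4\lambda Hs)$ have overlap bounded in terms of $\lambda$, $H$ and the doubling constant of $Y$. By (a), the balls of stage $j$ satisfy
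\[
\sum_B\mu(\lambda B')\leq C\big(\mu(f(K_j))+2^{-j}\varepsilon\big).
\]
The sets $f(K_j)$ are disjoint, so the sum over all stages is at most $C(\mu(Y)+\varepsilon)$. Finally, $D\cap\Omega_j\subset O_j$ for every $j$. The chosen balls therefore cover $D$, and we pass to a finite subcover.
\end{proof}

\subsection{The modulus inequality}

For the rest of the section, $X$ is $p$-CLP, $Y$ is $Q$-CLP, and $f\colon\Omega\to\Omega'$ is a homeomorphism between non-empty open subsets that satisfies $(D_H)$. The following proposition contains Theorem \ref{thm:modulus}.

\begin{proposition}\label{prop:modulus}
Suppose that $p\geq Q$. Let $D\subset\Omega$ be compact, and let $E,F\subset D$ be disjoint continua. Then
\[
\limsup_{k\to\infty}\Mod_p(\Gamma(E,F;D),k)\leq C\liminf_{k\to\infty}\Mod_Q(\Gamma(fE,fF),k),
\]
where $C$ depends only on $H$ and the data. If $p>Q$, then the left-hand side is zero.
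\end{proposition}

\begin{proof}
Let $(u,\mu)$ be a potential for $(fE,fF)$, and let $\delta\in(0,1/2)$. Choose $\varepsilon\in(0,\delta)$ so small that, on every ball of radius less than $\varepsilon$, the inequality \eqref{eq:potential} holds and the oscillation of $u$ is at most $\delta$. Let $B_i$ and $B_i'$ be given by Proposition \ref{prop:cover}. The function $w=u\circ f$ satisfies
\[
\osc(w,3B_i)^p\leq\osc(u,B_i')^p\leq\delta^{p-Q}\mu(\lambda B_i').
\]
By Proposition \ref{prop:mixed},
\[
\limsup_{k\to\infty}\Mod_p(\Gamma(E,F;D),k)\leq C\delta^{p-Q}(\mu(Y)+\delta).
\]
Let $\delta\to0$ and use the bound for $\mu(Y)$ in Theorem \ref{thm:potential}.
\end{proof}

To compare the exponents in the other direction, we need to invert $f$ on some open set. The chain argument below is adapted from the usual proof of Lemma \ref{lem:weak}.

\begin{lemma}\label{lem:baire}
Let $Z$ and $Z'$ be compact doubling spaces, with $Z$ being $\Lambda$-linearly connected. If a homeomorphism $h$ between non-empty open subsets of $Z$ and $Z'$ satisfies $(D_H)$, then $h$ is quasisymmetric on some non-empty open set.
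\end{lemma}

\begin{proof}
By Baire's theorem, one of the sets $\Omega_j$ associated with $h$ contains a ball $B(o,R)$, and we may assume that $R<1/j$. Let $x,a,b\in B(o,R/(10\Lambda))$ with $0<d(x,a)\leq d(x,b)=:r$. The points $x$ and $a$ lie in a connected subset of $\oB(x,\Lambda r)\subset B(o,R)$. In this subset, take a sequence $x=x_0,\dots,x_n=a$ with steps shorter than $r/(2H)$ and with $n$ minimal. Non-consecutive points are then at distance at least $r/(2H)$, so $n$ is bounded in terms of $H$, $\Lambda$ and the doubling constant.

For each $l<n$, one of the points $w\in\{x,b\}$ satisfies $r/2\leq d(x_l,w)<1/j$. By \eqref{eq:DH},
\[
d(hx_l,hx_{l+1})\leq H\,d(hx_l,hw)\leq H\big(d(hx_l,hx)+d(hx,hb)\big).
\]
So the quantity $d(hx_l,hx)+d(hx,hb)$ grows by a factor of at most $1+H$ at each step, and $d(hx,ha)\leq(1+H)^nd(hx,hb)$. Thus, $h$ is weakly quasisymmetric on $B(o,R/(10\Lambda))$. By Lemma \ref{lem:weak}, it is quasisymmetric on the component of this ball that contains $o$.
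\end{proof}

\begin{corollary}\label{cor:exponent}
We have $p=Q$.
\end{corollary}

\begin{proof}
Choose distinct points $a,b\in\Omega$ so close that $D=\oB(a,\lambda_3d(a,b))$ lies in $\Omega$. Let $E$ and $F$ be as in the proof of Lemma \ref{lem:LLC}(1). By Lemma \ref{lem:local}, we have $\Mod_p(\Gamma(E,F;D),k)\geq c_3$ for large $k$. Hence, Proposition \ref{prop:modulus} excludes $p>Q$.

By Lemma \ref{lem:baire}, the map $f$ is quasisymmetric on a non-empty open set $U$. Then $f^{-1}$ is quasiconformal on $f(U)$, and the same argument excludes $Q>p$.
\end{proof}

\subsection{Characterization of quasisymmetry}

We now follow the argument of Heinonen and Koskela \cite{HK98}.

\begin{lemma}\label{lem:triple}
For every $\theta\in(0,1]$, there is $H_\theta$, depending only on $\theta$, $H$ and the data, with the following property. Let $x,a,b\in\Omega$ satisfy $0<r:=d(x,a)\leq d(x,b)$ and $\oB(x,\lambda_{1/\theta}r)\subset\Omega$, where $\lambda_{1/\theta}$ is the constant of Lemma \ref{lem:local} for $X$. Suppose that there is a point
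\begin{equation}\label{eq:far}
y\in Y\setminus f(B(a,\theta r))\quad\text{with}\quad d(fx,y)\geq\theta\,d(fx,fa).
\end{equation}
Then $d(fx,fa)\leq H_\theta\,d(fx,fb)$.
\end{lemma}

\begin{proof}
Put $s=d(fx,fb)$, $S=d(fx,fa)$ and $A=\theta S/(2\Lambda^2s)$, where $\Lambda$ is the constant of Lemma \ref{lem:LLC} for $Y$. We must bound $A$, so we may assume that $A\geq2$. By Lemma \ref{lem:LLC}, there are a curve $E'$ from $fx$ to $fb$ and a curve $F'$ from $fa$ to $y$ such that
\[
E'\subset B(fx,2\Lambda s)\quad\text{and}\quad F'\cap B(fx,2\Lambda sA)=\varnothing.
\]

Follow $E'$ until it first leaves the open set $f(B(x,r))$. This part of $E'$ lies in the compact set $f(\oB(x,r))$, and its preimage $E\subset\oB(x,r)$ has diameter at least $r$. Similarly, following $F'$ until it first leaves $f(B(a,\theta r))$ gives a curve $F\subset\oB(a,\theta r)$ of diameter at least $\theta r$, with $fF\subset F'$. The continua $E$ and $F$ are disjoint and lie in $\oB(x,2r)$.

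Let $D=\oB(x,\lambda_{1/\theta}r)$. By Lemma \ref{lem:local}, Proposition \ref{prop:modulus} and \ref{CLP2} for $Y$,
\[
c_{1/\theta}\leq\limsup_{k\to\infty}\Mod_Q(\Gamma(E,F;D),k)\leq C\liminf_{k\to\infty}\Mod_Q(\Gamma(fE,fF),k)\leq C\psi(A).
\]
Since $\psi(A)\to0$ as $A\to\infty$, this bounds $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (2). The equality of the exponents is Corollary \ref{cor:exponent}. Given $o\in\Omega$, choose $R>0$ so small that
\[
\oB(o,(2\lambda_1+1)R)\subset\Omega\quad\text{and}\quad\diam f(B(o,3R))<\tfrac12\diam Y.
\]
Let $x,a,b\in B(o,R)$ with $0<d(x,a)\leq d(x,b)$. There is a point $y\in Y$ with $d(fx,y)\geq\frac12\diam Y$, and it satisfies \eqref{eq:far} with $\theta=1$. By Lemma \ref{lem:triple}, the map $f$ is weakly $H_1$-quasisymmetric on $B(o,R)$. Lemma \ref{lem:weak}, applied to the component of this ball that contains $o$, completes the proof of (2).

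For (1), we only need to show that a quasiconformal homeomorphism $f\colon X\to Y$ is quasisymmetric. Fix distinct points $q_1,q_2,q_3\in X$, and choose $\theta\in(0,1]$ so that
\[
d(q_i,q_j)\geq2\theta\diam X\quad\text{and}\quad d(fq_i,fq_j)\geq2\theta\diam Y\quad\text{for }i\neq j.
\]
Let $x,a,b\in X$ with $0<d(x,a)\leq d(x,b)$. At most one index $i$ has $d(a,q_i)<\theta\diam X$, and at most one has $d(fx,fq_i)<\theta\diam Y$. For a remaining index, the point $y=fq_i$ satisfies \eqref{eq:far}. So $f$ is weakly $H_\theta$-quasisymmetric. By Lemma \ref{lem:weak}, it is $\eta$-quasisymmetric, with $\eta$ depending only on $H$, $\theta$ and the data.
\end{proof}

\begin{remark}\label{rmk:regular}
In Lemma \ref{lem:triple}, we used three properties of $Y$: the doubling property, the conclusions of Lemma \ref{lem:LLC}, and the existence of potentials of small mass across thick annuli. The last one also holds if $Y$ is Ahlfors $Q$-regular. Indeed, given $y\in Y$, $r>0$ and $A\geq2$, let $u$ be the truncation to $[0,1]$ of $\log(d(\cdot,y)/r)/\log A$, and let
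\[
d\mu=C\big(d(\cdot,y)\log A\big)^{-Q}\,d\cH^Q\quad\text{on }B(y,2Ar)\setminus B(y,r/2).
\]
For a large enough $C$, we have $\osc(u,B(z,s))^Q\leq\mu(B(z,s))$ for all $z\in Y$ and $s<r/8$. Moreover, $\mu(Y)\leq C'(\log A)^{1-Q}$.

Therefore, a quasiconformal homeomorphism from a $Q$-CLP space onto an Ahlfors $Q$-regular space that satisfies the conclusions of Lemma \ref{lem:LLC} is quasisymmetric. Compact $Q$-Loewner spaces are $Q$-CLP \cite{BouK}, so this includes the compact case of the theorem in \cite{HK98}.
\end{remark}

\section{On hyperbolic groups and self-similar spaces}\label{sec:examples}

We recall the standard facts about a non-elementary hyperbolic group $G$ that we need. With a visual metric, $\partial G$ is compact and doubling. The group acts on it by quasisymmetric maps, and every orbit is dense. If $\partial G$ is connected, then it is linearly connected \cite{BoK}. Finally, every quasisymmetric homeomorphism between the boundaries of two such groups is induced by a quasi-isometry \cite{Pau,BS}.

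\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $f\colon\partial G\to\partial G'$ be quasiconformal. Both boundaries are continua, since they are homeomorphic and one of them is CLP. By Lemma \ref{lem:baire}, there is a non-empty open set $U\subset\partial G$ such that $q:=f|_U$ is quasisymmetric. Fix $x\in\partial G$. We show that $f$ is quasisymmetric near $x$.

Suppose first that $\partial G$ is CLP. Choose $g\in G'$ with $g(fx)\in f(U)$. Near $x$, the map $h=q^{-1}\circ g\circ f$ is a homeomorphism between open subsets of $\partial G$. By Lemma \ref{lem:compose}, it satisfies $(D_{H'})$ for some $H'$. Theorem \ref{thm:main}(2) was proved under this assumption, so $h$ is quasisymmetric near $x$. The same then holds for $f=g^{-1}\circ q\circ h$.

Suppose next that $\partial G'$ is CLP. Choose $g\in G$ with $gx\in U$. Near $q(gx)$, the map $h=f\circ g^{-1}\circ q^{-1}$ is a homeomorphism between open subsets of $\partial G'$. As before, it is quasisymmetric near $q(gx)$, and so $f=h\circ q\circ g$ is quasisymmetric near $x$.

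By compactness, there are $r_0>0$ and $H_0$ such that $f$ is weakly $H_0$-quasisymmetric on every ball of radius $r_0$. On the other hand, $d(fx,fb)$ is bounded from below when $d(x,b)\geq r_0$. Hence, $f$ is weakly quasisymmetric on $\partial G$, and Lemma \ref{lem:weak} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The Menger sponge and the Sierpi\'nski carpet are CLP by \cite{BouK}. A symmetric Laakso-type fractal space is CLP if and only if its conformal dimension is greater than one \cite[Sections 5 and 6]{AER}. So Theorem \ref{thm:main} applies to all of these spaces. By the theorem of Bonk and Merenkov \cite{BM}, every quasisymmetric self-homeomorphism of the standard carpet is a Euclidean isometry.
\end{proof}

Theorem \ref{thm:main} shows that attainment of the conformal dimension is not necessary for the local-to-global theorem. The following example, which is presumably well known, shows that attainment is not sufficient either, even for self-similar spaces without local cut points.

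\begin{example}
Equip the torus $(\R/\Z)^2$ with the metric $|x-x'|+|y-y'|^{1/2}$. This space is Ahlfors $3$-regular and approximately self-similar. Its horizontal circles have positive $3$-modulus, so it attains its conformal dimension \cite[Theorem 15.10]{He}.

Let $g\colon\R/\Z\to\R$ be smooth away from $0$, with $g(0)=0$ and $g(y)=y^2\sin(y^{-4})$ near $0$. Put $f(x,y)=(x+g(y),y)$. Since $g$ is differentiable everywhere, we have $d(fa,fb)/d(a,b)\to1$ as $b\to a$, for every $a$. Thus, $f$ is $1$-quasiconformal.

Now let $y_n=(\pi/2+n\pi)^{-1/4}$ and $\delta_n=(y_n-y_{n+1})^{1/2}$, so that $\delta_n$ is comparable to $y_n^{5/2}$. The points $(\delta_n,y_n)$ and $(0,y_{n+1})$ are both at distance $\delta_n$ from $(0,y_n)$. For large $n$, the corresponding distances between the images are $\delta_n$ and at least $y_n^2$, respectively. Their ratio is unbounded, so $f$ is not quasisymmetric.
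\end{example}

We close with two questions that our method does not answer. In Loewner spaces, the upper limit in the definition of quasiconformality can be replaced by a lower limit \cite{HK95,BKR}. Proposition \ref{prop:cover} uses all small scales at each point, and we do not know whether this replacement is possible in every CLP space. We also do not know whether Theorem \ref{thm:groups} holds for all hyperbolic groups whose boundaries are connected and have no local cut points.

\end{document}
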